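\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}\newcommand{\fq}{\mathfrak q}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
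\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\title{Local volume minimality of symmetric metrics under a lower bound on sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We solve the local form of the minimal volume problem for closed manifolds covered by an irreducible symmetric space of noncompact type which is not complex hyperbolic. Up to isometry, the symmetric metric uniquely minimizes volume among nearby metrics with the same lower bound on sectional curvature. This covers quaternionic and Cayley hyperbolic manifolds and every irreducible model of higher rank. We obtain the same result for ball quotients without holomorphic quadratic differentials.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Minimal volume and symmetric metrics}
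Let $M$ be a closed $n$-manifold. Shrinking a metric on $M$ lowers its volume and magnifies its curvature. Gromov \cite{Gromov} introduced the following invariant to measure how far one can go with bounded curvature.

\begin{dfn}[Minimal volume]
$\mathrm{MinVol}(M)=\inf\{\Vol(M,g):|\sec_g|\le1\}$.
\end{dfn}

On a hyperbolic surface the infimum is attained by the hyperbolic metrics, by the Gauss--Bonnet formula. Besson, Courtois and Gallot \cite{BCG2} proved that for $n\ge3$ a real hyperbolic metric is the unique minimizer. Connell and Farb asked what happens for the other symmetric spaces.

\begin{prob}[{\cite[Problem 10]{CF}}]\label{problem}
Let $M$ be a closed, nonpositively curved, locally symmetric manifold without local Euclidean factors. Compute $\mathrm{MinVol}(M)$. Is it realized by the locally symmetric metric?
\end{prob}

We always scale the symmetric metric $g_0$ so that $\min\sec_{g_0}=-1$. When the curvature of $g_0$ is not constant, the known results stop short of a sharp bound.
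\begin{enumerate}
\item[(1).] The minimal volume is positive \cite{Gromov,CF2,LS,Bucher}.
\item[(2).] In rank one, \cite{BCG2} gives $\mathrm{MinVol}(M)\ge(\delta/(n-1))^n\Vol(M,g_0)$, where $\delta<n-1$ is the volume entropy of $g_0$. For quaternionic hyperbolic manifolds of large dimension the factor is about $2^{-n}$.
\item[(3).] On complex hyperbolic surfaces, LeBrun \cite{LeBrun} showed that $g_0$ minimizes volume under a lower bound on a combination of sectional and scalar curvature.
\end{enumerate}
There are also local comparison theorems for scalar curvature \cite{BCG1}. They do not apply here: the condition $\sec\ge-1$ allows the scalar and Ricci curvatures to drop below those of $g_0$, even for arbitrarily small perturbations. We know of no earlier result showing that a symmetric metric of nonconstant negative or nonpositive curvature is even a local minimizer in Problem \ref{problem}.

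\subsection{Statements of the results}
\begin{thm}\label{main}
Let $(M,g_0)$ be a closed locally symmetric manifold of dimension $n\ge3$ with $\min\sec_{g_0}=-1$, whose universal cover $X$ is irreducible and of noncompact type. If $X=\CC\mathbf H^m$, assume that $M$ is a quotient by holomorphic isometries and that $H^0(M,\Sym^2\Omega^1)=0$. Fix $0<\alpha<1$. Then $g_0$ has a $C^{1,\alpha}$-neighborhood in which every smooth metric $g$ with $\sec_g\ge-1$ satisfies
$$\Vol(M,g)\ge\Vol(M,g_0).$$
Equality holds only if $g$ is isometric to $g_0$.
\end{thm}

The theorem needs no upper curvature bound. With one, closeness can be measured in the Gromov--Hausdorff distance.

\begin{cor}\label{GH}
For $(M,g_0)$ as in Theorem \ref{main} there is $\epsilon>0$ with the following property. Every closed Riemannian $n$-manifold $M'$ with $|\sec|\le1$ and $d_{GH}(M',M)<\epsilon$ has $\Vol(M')\ge\Vol(M)$, with equality only if $M'$ is isometric to $M$.
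\end{cor}

\begin{rmk}
These statements are local, and the neighborhoods depend on $M$. We do not compute $\mathrm{MinVol}(M)$, and we do not treat reducible $X$. On a ball quotient, the holomorphic quadratic differentials turn out to be exactly the nontrivial solutions of the linearized problem, and we do not decide what happens when they exist. See \cite{Klingler} for ball quotients without symmetric differentials of low degree.
\end{rmk}

\subsection{Outline of the proof}
The bound $\sec\ge-1$ is sharp for $g_0$ only on a small family of planes, the \emph{root planes}. Let $\cD h$ be the first variation of their curvature in the direction of a symmetric tensor $h$.
\begin{enumerate}
\item[(1).] Section \ref{s2} deduces the results from three assertions collected in Proposition \ref{key}. Up to quadratic errors $\cD h$ is nonnegative, and its integral is a multiple of the change of volume. So the change of volume controls $\|\cD h\|_{L^1}$. This way of combining a sign condition with a linear estimate is familiar from local boundary and length spectrum rigidity \cite{CDS,GL}.
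\item[(2).] Section \ref{s3} describes the root planes, expands the curvature and fixes a gauge.
\item[(3).] Section \ref{s4}, the main part, computes the kernel of $\cD$. We first trivialize $h$ along each totally geodesic plane of curvature $-1$, and then show that these trivializations come from one vector field on $M$. We use the raising and lowering operators of Guillemin and Kazhdan \cite{GK}, the rigidity argument of Calabi \cite{Calabi} in the form given by Koiso \cite{Koiso}, and ergodicity in commuting directions as in Mok's metric rigidity theorem \cite{Mok}. Related operators on compact symmetric spaces were studied by Gasqui and Goldschmidt \cite{GG}.
\item[(4).] If $X$ is Hermitian of higher rank, there are tensors which vanish on all root planes, and $\cD$ does not see them. Section \ref{s5} shows that they force the volume up at second order. For this we test the curvature bound on suitably tilted planes.
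\end{enumerate}

\section{Deduction of the main results}\label{s2}
Let $G$ be the identity component of the isometry group of $X$. From now on $M=\Gamma\backslash X$ with $\Gamma\subset G$. This loses nothing. A finite cover of $M$ has this form, and the volume inequality descends from the cover. If equality holds, then $g$ is locally isometric to $X$, and hence isometric to $g_0$ by Mostow rigidity \cite{Mostow}.

In Section \ref{s3} we define a parallel bundle $\cN$ of trace-free symmetric $2$-tensors. For a smooth symmetric $2$-tensor $h$ write $h=h_0+h_1$, with $h_0$ in $\cN^\perp$ and $h_1$ in $\cN$, and put
$$\epsilon=\|h\|_{C^1},\qquad\tau=\int_M\tr h,\qquad A=\|h_0\|_{W^{1,1}},\qquad B=\|h_1\|_{W^{1,2}}^2.$$
All norms and derivatives refer to $g_0$. The letters $c,C$ denote positive constants depending only on $(M,g_0)$, unless stated otherwise. Note that
\begin{equation}\label{interp}
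\|h\|_{W^{1,2}}^2\le C(\epsilon A+B).
\end{equation}

\begin{prop}\label{key}
Let $(M,g_0)$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(1).] Every smooth metric sufficiently $C^{1,\alpha}$-close to $g_0$ is isometric to a smooth metric $g_0+h$ with $\dv h_0=0$ and $\epsilon$ as small as we please.
\item[(2).] If $\dv h_0=0$, $\sec_{g_0+h}\ge-1$ and $\epsilon$ is small, then $A\le C(|\tau|+B)$.
\item[(3).] Under the same assumptions, $\tau\ge\frac34\|h_1\|_{L^2}^2+cB-C\epsilon(A+B)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} from Proposition \ref{key}]
Put $g$ in the form given by (1). We have
$$\sqrt{\det(1+h)}=1+\tfrac12\tr h+\tfrac18(\tr h)^2-\tfrac14|h|^2+O(|h|^3).$$
Together with \eqref{interp} and (3), this gives
$$\Vol(g)-\Vol(g_0)\ge\frac\tau2-\frac14\|h_1\|_{L^2}^2-C\epsilon(A+B)\ge\frac\tau6+\frac c3B-C\epsilon(A+B).$$
By (3) we also have $\tau\ge|\tau|-C\epsilon(A+B)$. So (2) shows that, for small $\epsilon$,
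$$\Vol(g)-\Vol(g_0)\ge c(A+B).$$
The right side is positive unless $h=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{GH}]
Let $(M_j,g_j)$ be closed $n$-manifolds with $|\sec|\le1$ converging to $M$ in the Gromov--Hausdorff sense. Their volumes converge to $\Vol(M)$ by \cite{Colding}. By the Cheeger--Gromov compactness theorem \cite{Peters}, a subsequence admits diffeomorphisms $\phi_j:M\to M_j$ with $\phi_j^*g_j\to g_0$ in $C^{1,\alpha}$. Theorem \ref{main} applies to these metrics for large $j$, so there is no sequence of counterexamples.
\end{proof}

\section{Setup and first computations}\label{s3}
\begin{notation}
Write $X=G/K$ and $\fg=\fk\oplus\fp$. The inner product $\langle\cdot,\cdot\rangle$ on $\fp$ and all tensors are extended complex multilinearly. Give $\Gamma\backslash G$ the invariant measure which projects to the Riemannian measure of $M$. Unmarked integrals are over $\Gamma\backslash G$, and $\cH=L^2(\Gamma\backslash G)$.

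A point of $\Gamma\backslash G$ identifies $\fp$ with a tangent space of $M$. So for a covariant tensor $T$ on $M$ and $x_i\in\fp_\CC$, we can regard $T(x_1,\dots,x_r)$ as a function on $\Gamma\backslash G$. Elements of $\fg_\CC$ act on functions as left invariant vector fields. For $x,y,z\in\fp_\CC$ and $k\in\fk_\CC$,
$$(\nabla_xT)(x_1,\dots,x_r)=x\,T(x_1,\dots,x_r),\qquad k\,T(x_1,\dots,x_r)=\sum_iT(\dots,[k,x_i],\dots),$$
and $R(x,y)z=-[[x,y],z]$. Since $\fp$ is irreducible, every unit vector $x\in\fp$ satisfies
\begin{equation}\label{schur}
\int h(x,x)=\frac1n\int_M\tr h.
\end{equation}
\end{notation}

\subsection{Root planes}
Let $\beta$ be a longest restricted root and let $d-1$ be its multiplicity. We use the following facts, dual to those in \cite{Helgason}. The minimum of the curvature is $-|\beta|^2$, so $|\beta|=1$. The root spaces of $\pm\beta$ generate a subalgebra $\fl\cong\mathfrak{so}(d,1)$. The space $\fq=\fl\cap\fp$ is tangent to a totally geodesic copy of $\RR\mathbf H^d$ of curvature $-1$.

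Let $u\in\fq$ be dual to $\beta$, let $v\in\fq$ be a unit vector orthogonal to $u$, and let $P=\mathrm{span}(u,v)$.

\begin{dfn}[Root planes]
The \emph{root planes} are the $K$-translates of $P$. We denote by $\cN\subset\Sym^2\fp^*$ the space of forms vanishing on every root plane, and also the corresponding parallel bundle on $M$.
\end{dfn}

Every plane in $\fq$ is a root plane. Elements of $\cN$ are trace-free, as one sees by averaging over $K$. We have $[[u,v],u]=-v$ and $[[u,v],v]=u$. Put
$$E=u-iv,\qquad F=u+iv,\qquad H=[E,F]=2i[u,v].$$
Then $[H,E]=2E$ and $[H,F]=-2F$.

The eigenvalues of $\ad(2u)$ lie in $\{0,\pm1,\pm2\}$, and the eigenspaces for $\pm2$ are the root spaces of $\pm\beta$. The element $H$ is conjugate to $2u=E+F$ under the complex group generated by $E$ and $F$. So $\ad H$ defines a grading
$$\fg_\CC=\bigoplus_{j=-2}^2(\fk_j\oplus\fp_j),\qquad\fk_{\pm2}\oplus\fp_{\pm2}\subset\fl_\CC.$$
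On $\fq$ the element $[u,v]$ rotates $P$ and kills its orthogonal complement. Hence $\fp_2=\CC E$. If $d=2$, then $\fk_{\pm2}=0$, so $\fp_0$ commutes with $E$ and $F$.

The line $\CC E$ is stable under the parabolic subalgebra $\fk_0\oplus\fk_1\oplus\fk_2$, so $E$ is a highest weight vector for $K$. Let $\cO=\CC\cdot KE$. This is the cone of highest weight vectors in the module generated by $E$, and it is an irreducible variety. There are two cases.
\begin{enumerate}
\item[(i).] If $X$ is not Hermitian, then $\fp_\CC$ is irreducible, $\cO$ spans it, and $\overline\cO=\cO$.
\item[(ii).] If $X$ is Hermitian, then $\fp_\CC=\fp^+\oplus\fp^-$, and we may assume that $\cO$ spans $\fp^+$. Here $d=2$, since otherwise a rotation of $\fq$ would carry $E\in\fp^+$ to $F\in\fp^-$.
\end{enumerate}
In both cases a nonzero real covector does not vanish identically on $\cO$.

\begin{lem}\label{polar}
\begin{enumerate}
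\item[(1).] A bihomogeneous polynomial vanishing at $(\kappa E,\kappa F)$ for all $\kappa\in K$ vanishes on $\cO\times\overline\cO$.
\item[(2).] If $X$ is not Hermitian, then $\cN=0$.
\item[(3).] If $X$ is Hermitian, then every $h\in\cN$ has type $(2,0)+(0,2)$ and, viewed as an endomorphism, maps $P$ into $\fp_0$.
\end{enumerate}
\end{lem}
\begin{proof}
The identity in (1) extends holomorphically to $\kappa\in K_\CC$. The stabilizers of $\CC E$ and $\CC F$ are opposite parabolic subgroups, so the orbit of this pair of lines is dense in $\mathbb P\cO\times\mathbb P\overline\cO$. This proves (1).

By (1), a form $h\in\cN$ vanishes on $\cO\times\overline\cO$. This gives (2) and the statement about the type in (3). Next, $\fp_1=[\fk_{-1},E]\subset\fp^+$, so $\fp_{-1}\oplus\fp_{-2}\subset\fp^-$, and $h(E,\cdot)$ vanishes there. Differentiating $h(\kappa E,\kappa E)=0$ shows that $h(E,\cdot)$ also vanishes on $\fp_1\oplus\fp_2$. Thus $hE\in\fp_0$.
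\end{proof}

\subsection{Expansion of the curvature}
For $g=g_0+h$ put
$$N_g(x,y)=g(R^g(x,y)y,x)+g(x,x)g(y,y)-g(x,y)^2.$$
Then $\sec_g\ge-1$ means that $N_g\ge0$. The difference of the two Levi-Civita connections, with its index lowered by $g$, is
$$\Theta(x,y)(w)=\tfrac12\big(\nabla_xh(y,w)+\nabla_yh(x,w)-\nabla_wh(x,y)\big).$$
The usual formula for the curvature in terms of this difference gives the exact identity $N_g=N_{g_0}+\cS h+Q$, where
\begin{align}
\cS h(x,y)={}&xy\,h(x,y)-\tfrac12x^2h(y,y)-\tfrac12y^2h(x,x)+h(R(x,y)y,x)\notag\\
&+h(x,x)\langle y,y\rangle+h(y,y)\langle x,x\rangle-2h(x,y)\langle x,y\rangle,\label{S}\\
Q(x,y)={}&h(x,x)h(y,y)-h(x,y)^2\notag\\
&+g^{-1}(\Theta(x,y),\Theta(x,y))-g^{-1}(\Theta(x,x),\Theta(y,y)).\label{Q}
\end{align}
Like $N_g$, the form $\cS h(x,y)$ is quadratic in $x\wedge y$.

\begin{dfn}[Linearized curvature of root planes]
We define $\cD h=\cS h(u,v)$, a function on $\Gamma\backslash G$.
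\end{dfn}

Put $f=h(E,E)$ and $\psi=\frac12(h(u,u)+h(v,v))$. Using $[u,v]\,h(u,v)=h(u,u)-h(v,v)$, we can rewrite \eqref{S} as
\begin{equation}\label{D}
\cD h=\psi-\tfrac12(u^2+v^2)\psi+\tfrac14\re F^2f.
\end{equation}
In particular $\cD h_1=0$, and $\int\cD h=\tau/n$ by \eqref{schur}. Also $\cD(\cL_Vg_0)=0$ for every vector field $V$, because along the flow of $V$ the quantity $N_g(u,v)$ is nonnegative and initially zero. We identify vector fields with $1$-forms.

\subsection{The gauge and the symbol}
Let $\cH_w\subset\cH$ be the subspace on which $H=w$. The adjoint of $E$ is $-F$, so a smooth $\phi\in\cH_w$ satisfies
\begin{equation}\label{energy}
\|E\phi\|^2=\|F\phi\|^2+w\|\phi\|^2.
\end{equation}
Suppose only that $\phi\in\cH_w$ and that the distribution $E\phi$ lies in $\cH$. By Friedrichs' mollification lemma, $\phi$ is a limit of smooth $\phi_j\in\cH_w$ with $E\phi_j\to E\phi$. Consequently, \emph{for $w>0$ the operator $E$ is injective on $\cH_w$ and has closed range}.

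\begin{proof}[Proof of Proposition \ref{key}(1)]
We follow Ebin's construction of a slice \cite{Ebin}. The operator $V\mapsto(\cL_Vg_0)_0$ is injective. Indeed, a vector field in its kernel satisfies $E\,V(E)=0$, and $V(E)\in\cH_2$. Its symbol is injective too: if $\xi\ne0$ is real and $\xi(z)\lambda(z)=0$ on the irreducible variety $\cO$, then $\lambda=0$ on $\cO$. So $V\mapsto\dv(\cL_Vg_0)_0$ is an isomorphism $C^{2,\alpha}\to C^{0,\alpha}$.

Let $\phi=\exp V$, and consider the equation
$$\phi^*\dv(\phi_*g-g_0)_0=0.$$
Its left side is a smooth function of the $2$-jet of $V$ and the $1$-jet of $g$ at the same point. It therefore defines a smooth map $C^{1,\alpha}\times C^{2,\alpha}\to C^{0,\alpha}$ near $(g_0,0)$. The derivative in $V$ is the isomorphism above, up to sign. The implicit function theorem gives a small solution $V$, which is smooth by elliptic regularity when $g$ is smooth. Take $h=\phi_*g-g_0$.
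\end{proof}

\begin{lem}\label{symbol}
The operator $h\mapsto(\cD h,\nabla\dv h)$ on sections of $\cN^\perp$ has injective symbol.
\end{lem}
\begin{proof}
Let $h\in\cN^\perp$ be killed by the symbol at a real covector $\xi\ne0$. By Lemma \ref{polar}(1),
\begin{equation}\label{sym}
\xi(z')^2h(z,z)+\xi(z)^2h(z',z')=2\xi(z)\xi(z')h(z,z'),\qquad z\in\cO,\ z'\in\overline\cO.
\end{equation}
Fixing $z'$ with $\xi(z')\ne0$ shows that $h(z,z)=\xi(z)\lambda(z)$ on $\cO$ for a linear form $\lambda$. We can take $\lambda$ real. In case (ii) we extend it from $\fp^+$ by conjugation. In case (i) the form $\bar\lambda$ satisfies the same identity, and so equals $\lambda$.

Let $\xi\odot\lambda$ be the symmetric product. The form $h'=h-\xi\odot\lambda$ also satisfies \eqref{sym}, and $h'(z,z)=h'(z',z')=0$. Hence $h'(z,z')=0$, so $h'\in\cN$. Finally $h(\xi,\cdot)=0$, which gives $|h|^2=\langle h,\xi\odot\lambda\rangle=0$.
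\end{proof}

\section{The kernel of the linearized curvature}\label{s4}
The goal of this section is the following.

\begin{prop}\label{kernel}
Let $h$ be a smooth symmetric $2$-tensor with $\cD h=0$.
\begin{enumerate}
\item[(1).] If $X$ is not complex hyperbolic, then $h-\cL_Vg_0$ is a section of $\cN$ for some smooth vector field $V$.
\item[(2).] If $X=\CC\mathbf H^m$ with $m\ge2$, then $h=\cL_Vg_0+q+\bar q$ for a smooth vector field $V$ and some $q\in H^0(M,\Sym^2\Omega^1)$.
\end{enumerate}
\end{prop}

Throughout the section $\cD h=0$ and $f=h(E,E)$. Then $f\in\cH_4$, and $f$ is killed by $\fk_1\oplus\fk_2$.

\subsection{Solving along the root planes}
We use the Howe--Moore theorem \cite{HM}: the matrix coefficients of vectors in $\cH$ orthogonal to the constants vanish at infinity on $G$. In particular, $\cH_4$ contains no nonzero eigenvector of a one-parameter group $\exp(tY)$ with $0\ne Y\in\fp$.

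\begin{lem}\label{leaf}
If $X$ is not complex hyperbolic, then $f=E\phi$ for some $\phi\in\cH_2$ killed by $\fk_2$.
\end{lem}
\begin{proof}
\textbf{Case 1: $d\ge3$.} Restrict $h$ to $\fq$ and differentiate only in directions of $\fq$. We work with tensors on $\fq$ which are equivariant under $\fl\cap\fk$ and take values in the $\fl$-smooth vectors of $\cH$. They obey the tensor calculus of $\RR\mathbf H^d$, and integration by parts is valid because $\cH$ is unitary.

On such $1$-forms, $\nabla^*\nabla$ differs by a constant from the Nelson Laplacian of $\fl$. The latter is essentially self-adjoint, and the common domain of its powers is the space of smooth vectors \cite{Nelson}. So $\nabla^*\nabla+d-1$ is invertible on these $1$-forms. This operator is the composition of $V\mapsto\cL_Vg_0$ with the Bianchi operator $-\dv+\frac12\nabla\tr$. Hence we can choose $V$ so that the Bianchi operator kills $h'=h|_\fq-\cL_Vg_0$.

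All planes in $\fq$ are root planes, so $h'$ solves the linearized equation of constant curvature $-1$. Its contraction is the linearized Einstein equation, which in this gauge reads
$$\nabla^*\nabla h'=2h'-2(\tr h')g_0.$$
The trace gives $(\nabla^*\nabla+2d-2)\tr h'=0$, so $\tr h'=0$. The Weitzenb\"ock formula for $1$-forms with values in the cotangent bundle now gives
$$0\le\|d^\nabla h'\|^2+\|\dv h'\|^2=\|\nabla h'\|^2-d\|h'\|^2=(2-d)\|h'\|^2.$$
Thus $h'=0$, and $f=E\phi$ with $\phi=2V(E)$. Since $\fk_2\subset\fl_\CC$ and $[\fk_2,E]=0$, equivariance gives $\fk_2\phi=0$.

\medskip
In the remaining cases $d=2$. Then $\fk_2=0$, and $X$ has rank at least two. Let $\Pi$ be the orthogonal projection of $\cH_4$ onto the complement of the range of $E$. This range is closed, so we must show that $f_0=\Pi f$ vanishes. Note that $\Pi$ commutes with every subgroup of $G$ which centralizes $E$ and $F$.

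Write $\equiv$ for congruence modulo $E\,C^\infty(\Gamma\backslash G)$. By Lemma \ref{polar}(1), $\cS h(E,z)=0$ for every $z\in\overline\cO$. Since $E$ and $z$ are null vectors, \eqref{S} gives
\begin{equation}\label{star}
z^2f\equiv h(E,x(z)),\qquad x(z)=2R(E,z)z-4\langle E,z\rangle z.
\end{equation}

We first record a criterion. Suppose that $E'\in\fp_0$, $F'=\overline{E'}$ and $H'=[E',F']$ satisfy the same relations as $E,F,H$. This triple commutes with the first one, and $H'f=0$. We claim that
\begin{equation}\label{crit}
(E')^jf\equiv0\ \text{ for some }j\ge1\quad\Longrightarrow\quad f_0=0.
\end{equation}
Indeed, $f_0$ is a smooth vector for the new triple, with $H'f_0=0$ and $(E')^jf_0=0$. By \eqref{energy} for the new triple, $E'$ is injective in positive weight. So $E'f_0=0$, and then $F'f_0=0$. The Howe--Moore theorem gives $f_0=0$.

\medskip
\textbf{Case 2: the restricted root system is not $A_2$ or $G_2$.} There is a longest root $\beta'$ orthogonal to $\beta$. Neither of $\beta\pm\beta'$ is a root, so the subalgebras of $\beta$ and $\beta'$ commute. The Weyl group carries $\beta$ to $\beta'$. Hence some $\kappa\in K$ moves $P$ to a plane commuting with $P$. Take $E'=\kappa F\in\overline\cO$. Then $x(E')=0$, so $(E')^2f\equiv0$, and \eqref{crit} applies.

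\medskip
\textbf{Case 3: $G=\mathrm{SL}(3,\RR)$.} We may project $f$ and \eqref{star} to an irreducible summand of $\cH$. The module $\fp_\CC$ is five-dimensional, and $\fk_1=\CC k$. Write
$$z=e^{s\ad k}F=\sum_{j=0}^4s^jF_j,\qquad F_j\in\fp_{j-2},$$
and put $U=F_1F_3+F_3F_1$. Since $F_4\in\CC E$ and $FEf=EFf-4f$, the function $(F_0F_4+F_4F_0)f$ is congruent to a multiple of $f$. The coefficient of $s^4$ in $x(z)$ lies in $\fp_2=\CC E$. So the coefficient of $s^4$ in \eqref{star} gives
$$(F_2^2+U)f\equiv c_1f,\qquad c_1\in\CC.$$
The $K$-invariant element of $\fp_\CC\otimes\fp_\CC$ is proportional to $\sum_j(-1)^j\binom4j^{-1}F_j\otimes F_{4-j}$. As an operator it is a linear combination of the Casimir elements of $G$ and $K$, and both act on $f$ by scalars. Hence
$$(\tfrac16F_2^2-\tfrac14U)f\equiv c_2f,\qquad c_2\in\CC.$$
Eliminating $U$, we find that $F_2^2f$ is congruent to a multiple of $f$. Now $F_2$ is a nonzero multiple of some $Y\in\fp$ commuting with $E$ and $F$. So $Y^2f_0$ is a multiple of $f_0$. If $f_0\ne0$, the span of $f_0$ and $Yf_0$ contains an eigenvector of $Y$, which contradicts the Howe--Moore theorem.

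\medskip
\textbf{Case 4: $G$ is split of type $G_2$.} Here $\fk_\CC=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ and $\fp_\CC=\CC^2\otimes\Sym^3\CC^2$. The space $\fk_1$ is spanned by the raising operators $k,l$ of the two factors, with weights $(2,0)$ and $(0,2)$. Write
$$z=e^{s\ad k+t\ad l}F=\sum_{i=0}^1\sum_{j=0}^3s^it^jF_{ij}.$$
The vector $F_{ij}$ has weight $(2i-1,2j-3)$ and lies in $\fp_{i+j-2}$, and $E$ is a multiple of $F_{13}$. Comparing weights gives the following facts.
\begin{enumerate}
\item[(a).] The coefficient of $s^2$ in $x(z)$ is zero, since its first weight would be $3$.
\item[(b).] Both $F_{11}$ and $F_{12}$ commute with $F_{10}$ and with $E$.
\item[(c).] We have $[F_{11},F_{12}]\in\CC k$ and $[k,F_{10}]=0$.
\end{enumerate}
By (a) and (b), the coefficients of $s^2t$ and $s^2t^2$ in \eqref{star} are
$$F_{11}F_{10}f\equiv0,\qquad F_{11}^2f+2F_{12}F_{10}f\equiv0.$$
By (b) we may apply $F_{11}$ and $F_{12}$ to congruences. By (c) and $kf=0$,
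$$F_{11}F_{12}F_{10}f=F_{12}F_{11}F_{10}f\equiv0.$$
Therefore $F_{11}^3f\equiv0$. The vector $F_{11}\in\fp_0$ is a root vector for a compact Cartan subalgebra, so a multiple of it can serve as $E'$ in \eqref{crit}.

\medskip
When $d=2$, the only spaces with root system $A_2$ or $G_2$ are those of Cases 3 and 4. So all cases are covered.
\end{proof}

\subsection{From the root planes to the manifold}
The function $\phi$ is so far only square integrable. The next formula, a version of the Cauchy--Pompeiu formula, allows us to differentiate it. Let $T_t$ be right translation by $\exp(tu)$, and let $\pr_w$ be the orthogonal projection onto $\cH_w$.

\begin{lem}\label{cauchy}
If $\phi\in\cH_2$ and $E\phi\in\cH$, then
$$\phi=-\int_0^\infty\cosh^{-2}(t/2)\,\pr_2T_tE\phi\,dt.$$
\end{lem}
\begin{proof}
By approximation we may assume that $\phi$ is smooth. Put $\mu(t)=\pr_2T_t\phi$. We have
$$HT_t=T_t\big(\cosh t\cdot H+\sinh t\cdot(E-F)\big).$$
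Applying this to $\phi$ and projecting to $\cH_2$ gives $\pr_2T_t(F-E)\phi=2\tanh(t/2)\mu$. Since $u=\frac12(E+F)$, it follows that
$$\mu'=\pr_2T_tE\phi+\tanh(t/2)\mu.$$
Thus $(\cosh^{-2}(t/2)\mu)'=\cosh^{-2}(t/2)\pr_2T_tE\phi$. Integrate, using that $\mu$ is bounded and $\mu(0)=\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kernel}(1)]
Let $\phi$ be given by Lemma \ref{leaf}, and let $k\in\fk_1$. Then
$$k\pr_2T_tf=\pr_3T_t\big(\Ad(e^{-tu})k\big)f.$$
The vector $k$ lies in a sum of two-dimensional modules for $E,F,H$, on which $\ad u$ has eigenvalues $\pm\frac12$. So the displayed function has norm $O(e^{t/2})$, whereas $\cosh^{-2}(t/2)=O(e^{-t})$. Lemma \ref{cauchy} shows that $k\phi\in\cH_3$. Since $E(k\phi)=kf=0$, we obtain $k\phi=0$.

The centralizer of $H$ in $K$ acts on $E$ by a character $\chi$ and on $f$ by $\chi^2$. Since $E$ is injective on $\cH_2$, it acts on $\phi$ by $\chi$. Hence $\phi$ is a highest weight vector for $K$ with the same weight as $E$. There is therefore an equivariant linear map $W:\mathrm{span}\,\cO\to\cH$ with $W(E)=\phi$. In other words, $W$ is a square integrable complex $1$-form on $M$, of type $(1,0)$ in the Hermitian case, such that
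$$h(z,z)=(\nabla_zW)(z),\qquad z\in\cO.$$
The right side has injective symbol, as in the proof of Proposition \ref{key}(1), so $W$ is smooth.

We can take $W$ real. In the Hermitian case replace it by $W+\overline W$. Otherwise $\overline W$ solves the same equation, and so equals $W$ by the injectivity of $E$. The tensor $h'=h-\frac12\cL_Wg_0$ now satisfies $h'(E,E)=0$ and $\cD h'=0$. By \eqref{D}, its function $\psi$ solves $\psi=\frac12(u^2+v^2)\psi$. Multiplying by $\psi$ and integrating gives $\psi=0$. So $h'$ vanishes on every root plane.
\end{proof}

\subsection{The complex hyperbolic case}
\begin{proof}[Proof of Proposition \ref{kernel}(2)]
Here $\cO=\fp^+$. Choose an orthogonal basis $E_1,\dots,E_m$ of $\fp^+$ whose vectors have the same length as $E$. Put $F_i=\overline{E_i}$ and $H_{ij}=[E_i,F_j]$. The $F_i$ commute with each other, and
\begin{equation}\label{su}
[H_{ij},E_r]=\delta_{jr}E_i+\delta_{ij}E_r,\qquad[H_{ij},F_r]=-\delta_{ir}F_j-\delta_{ij}F_r.
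\end{equation}
Let $q$ be the $(2,0)$-part of $h$, and put $q_{rs}=q(E_r,E_s)$. The operator $V\mapsto(\cL_Vg_0)^{2,0}$ has injective symbol. After subtracting a smooth Lie derivative from $h$, we may therefore assume that $q$ is orthogonal to its range. This means that
\begin{equation}\label{divq}
\sum_rF_rq_{rs}=0.
\end{equation}

Put $\omega=F^2f$. We claim that $\int\omega\psi=\int\omega^2=0$. Integration by parts gives
$$\int\omega\psi=\frac12\int q(E,E)\,F^2h(E,F),\qquad\int\omega^2=\int q(E,E)\,F^4q(E,E).$$
Average the integrands over $K$. This replaces them by sums of terms in which each $E$ is contracted with an $F$. In every such term, at least one argument of the first factor $q$ is contracted with a derivative. The derivatives commute, so we can move this one onto the first factor. The result vanishes by \eqref{divq}, and the claim follows.

Multiply \eqref{D} by $\psi$ and integrate. This gives $\psi=0$, so $h=q+\bar q$. Then $\re\omega=0$ by \eqref{D}, so $\int|\omega|^2=-\int\omega^2=0$. By polarization, $F_iF_jq_{rs}=0$ for all indices.

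On the other hand, \eqref{su} and \eqref{divq} give $\sum_jH_{ji}F_jq_{rs}=-(m-1)F_iq_{rs}$. Summing over all indices, we obtain
\begin{align*}
0=\sum\langle F_iF_jq_{rs},F_jF_iq_{rs}\rangle_\cH
&=-\sum\langle(F_iE_j+H_{ji})F_jq_{rs},F_iq_{rs}\rangle_\cH\\
&=\sum_{r,s}\Big\|\sum_jE_jF_jq_{rs}\Big\|^2+(m-1)\sum\|F_iq_{rs}\|^2.
\end{align*}
Since $m\ge2$, all $F_iq_{rs}$ vanish. Thus $q$ is holomorphic.
\end{proof}

\begin{rmk}
Conversely, \eqref{D} shows that $\cD(q+\bar q)=0$ for every holomorphic $q$. This is the only reason for the extra hypothesis in Theorem \ref{main}.
\end{rmk}

\section{Estimating the nonlinear terms}\label{s5}
We begin with the linear estimate that follows from Section \ref{s4}.

\begin{lem}\label{L1}
Let $M$ be as in Theorem \ref{main}. If $\dv h_0=0$, then $A\le C\|\cD h\|_{L^1}$.
\end{lem}
\begin{proof}
Along each fiber of $\Gamma\backslash G\to M$, the function $\cD h$ lies in a fixed finite-dimensional space. So $T=(\cD,\nabla\dv)$ is a second order differential operator from $\cN^\perp$ to a vector bundle of finite rank on $M$. Its symbol is injective by Lemma \ref{symbol}.

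Suppose that $Th_0=0$. Then $\dv h_0$ is parallel, hence zero. By Proposition \ref{kernel} we have $h_0=(\cL_Vg_0)_0$, so $\|h_0\|_{L^2}^2=\int_M\langle h_0,\cL_Vg_0\rangle=0$. Thus $T$ is injective, and it has the pseudodifferential left inverse $(T^*T)^{-1}T^*$ of order $-2$. Pseudodifferential operators of negative order on a closed manifold are bounded on $L^1$. So this left inverse maps $L^1$ to $W^{1,1}$. Since $\cD h=\cD h_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(2)]
We have $N_{g_0}(u,v)=0\le N_g(u,v)$. So \eqref{Q} gives the pointwise bound
$$\cD h\ge-C(|h|^2+|\nabla h|^2).$$
Since $\int\cD h=\tau/n$, Lemma \ref{L1} and \eqref{interp} give
$$A\le C\|\cD h\|_{L^1}\le C(|\tau|+\epsilon A+B).$$
For small $\epsilon$ the term $\epsilon A$ can be absorbed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(3)]
We write $\approx$ for equality up to $O(\epsilon(A+B))$. If $\cN=0$, then $B=0$, and it is enough to integrate the pointwise bound above. So assume that $X$ is Hermitian.

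By Lemma \ref{polar}(3), the functions $a=h_1u$ and $b=h_1v$ take values in $\fp_0$, which is orthogonal to $P$ and commutes with it. We will integrate the inequality $N_g(u-a,v-b)\ge0$. Put
$$I=\int|va-ub|^2,\qquad J=\int(|a|^2+|b|^2).$$
By \eqref{schur}, $\int|a|^2=\int|b|^2=J/2$ and $J=\frac2n\|h_1\|_{L^2}^2$. Since $[u,v]$ commutes with $\fp_0$, it acts on the function $a$ by $[u,v]a=-b$. Two integrations by parts give
\begin{equation}\label{parts}
\int\langle ua,vb\rangle=\int\langle va,ub\rangle-\frac J2.
\end{equation}

Expand $N_g(u-a,v-b)$ by \eqref{S} and \eqref{Q}. Second derivatives of $h$ occur linearly, and when they are multiplied by components of $a$ or $b$ we integrate by parts once. After this, every term of degree at least three in $h$ is $O(\epsilon\|h\|_{W^{1,2}}^2)$, and every quadratic term containing $h_0$ is $O(\epsilon A)$. By \eqref{interp} both kinds are $\approx0$. Four contributions remain.
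\begin{enumerate}
\item[(1).] The linear term is $\int\cD h=\tau/n$.
\item[(2).] Since $a$ and $b$ commute with $P$, we have $\int N_{g_0}(u-a,v-b)\approx J$.
\item[(3).] The bundle $\cN$ is parallel, so all covariant derivatives of $h_1$ vanish on $P\times P$. By \eqref{S}, the derivative of $\cS h_1$ at $(u,v)$ in the direction $(a,b)$ is therefore
$$\langle uvb-v^2a,a\rangle+|a|^2+\langle uva-u^2b,b\rangle+2|b|^2.$$
By \eqref{parts} its integral is $I+2J$. It enters with a minus sign.
\item[(4).] For $h_1$ we have $\Theta(u,u)=ua$, $\Theta(v,v)=vb$ and $\Theta(u,v)=\frac12(ub+va)$. So by \eqref{parts},
$$\int Q(u,v)\approx\int\Big(\frac14|ub+va|^2-\langle ua,vb\rangle\Big)=\frac I4+\frac J2.$$
\end{enumerate}
Adding these, we find
$$0\le\int N_g(u-a,v-b)\approx\frac\tau n-\frac34I-\frac12J,$$
and hence
\begin{equation}\label{second}
\tau\ge\frac{3n}4I+\|h_1\|_{L^2}^2-C\epsilon(A+B).
\end{equation}

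It remains to bound $B$. The first order operator $h_1\mapsto va-ub$ on sections of $\cN$ has injective symbol. Indeed, if $h_1$ is killed by the symbol at a real $\xi\ne0$, then Lemma \ref{polar}(1) gives
$$\xi(z')h_1z=\xi(z)h_1z',\qquad z\in\cO,\ z'\in\overline\cO.$$
The left side lies in $\fp^-$ and the right side in $\fp^+$, so both vanish. Thus $h_1$ kills $\cO$, and being real it is zero. The elliptic estimate now gives $B\le C(I+\|h_1\|_{L^2}^2)$. Inserting this into \eqref{second}, we conclude that
$$\tau\ge\tfrac34\|h_1\|_{L^2}^2+cB-C\epsilon(A+B).\qedhere$$
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BCG1} G. Besson, G. Courtois and S. Gallot, \emph{Volume et entropie minimale des espaces localement sym\'etriques}, Invent. Math. 103 (1991).
\bibitem{BCG2} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).
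\bibitem{Bucher} M. Bucher-Karlsson, \emph{Simplicial volume of locally symmetric spaces covered by $\mathrm{SL}_3\RR/\mathrm{SO}(3)$}, Geom. Dedicata 125 (2007).
\bibitem{Calabi} E. Calabi, \emph{On compact, Riemannian manifolds with constant curvature I}, Proc. Sympos. Pure Math. 3 (1961).
\bibitem{Colding} T. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).
\bibitem{CF} C. Connell and B. Farb, \emph{Some recent applications of the barycenter method in geometry}, Proc. Sympos. Pure Math. 71 (2003); arXiv:math/0204093.
\bibitem{CF2} C. Connell and B. Farb, \emph{The degree theorem in higher rank}, J. Differential Geom. 65 (2003).
\bibitem{CDS} C. Croke, N. Dairbekov and V. Sharafutdinov, \emph{Local boundary rigidity of a compact Riemannian manifold with curvature bounded above}, Trans. Amer. Math. Soc. 352 (2000).
\bibitem{Ebin} D. Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. 15 (1970).
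\bibitem{GG} J. Gasqui and H. Goldschmidt, \emph{Radon transforms and the rigidity of the Grassmannians}, Ann. of Math. Studies 156 (2004).
\bibitem{Gromov} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).
\bibitem{GL} C. Guillarmou and T. Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. 190 (2019).
\bibitem{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved $2$-manifolds}, Topology 19 (1980).
\bibitem{Helgason} S. Helgason, \emph{Totally geodesic spheres in compact symmetric spaces}, Math. Ann. 165 (1966).
\bibitem{HM} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).
\bibitem{Klingler} B. Klingler, \emph{Symmetric differentials, K\"ahler groups and ball quotients}, Invent. Math. 192 (2013).
\bibitem{Koiso} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978).
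\bibitem{LS} J.-F. Lafont and B. Schmidt, \emph{Simplicial volume of closed locally symmetric spaces of non-compact type}, Acta Math. 197 (2006).
\bibitem{LeBrun} C. LeBrun, \emph{Ricci curvature, minimal volumes, and Seiberg--Witten theory}, Invent. Math. 145 (2001).
\bibitem{Mok} N. Mok, \emph{Uniqueness theorems of Hermitian metrics of seminegative curvature on quotients of bounded symmetric domains}, Ann. of Math. 125 (1987).
\bibitem{Mostow} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies 78 (1973).
\bibitem{Nelson} E. Nelson, \emph{Analytic vectors}, Ann. of Math. 70 (1959).
\bibitem{Peters} S. Peters, \emph{Convergence of Riemannian manifolds}, Compositio Math. 62 (1987).
\end{thebibliography}
\end{document}
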